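\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sK}{\mathsf{K}}
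\newcommand{\sM}{\mathsf{M}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\pa}{\partial}
\newcommand{\hx}{\hat{x}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\hn}[1]{[\![#1]\!]}

\begin{document}
\title[Moving point defects]{Moving point defects in magnetoviscoelastic fluids in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the equations for a three-dimensional magnetoviscoelastic fluid are locally well-posed when the magnetization has finitely many hedgehog singularities, whose positions are among the unknowns. No smallness or symmetry is assumed. The defects travel along real analytic curves. Each of them is carried by the fluid, and the velocity satisfies a H\"older estimate at the defect with an exponent that is computed from the material constants. Furthermore, every energy minimizer, singular or not, is dynamically stable, and every solution that stays bounded in the state space converges to a single equilibrium. The results cover the simplified Ericksen--Leslie system. Well-posedness and stability also hold for the Landau--Lifshitz--Gilbert equation and the harmonic map heat flow.
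\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\bR^3$ be a bounded smooth domain with outer unit normal $\nu$. We are concerned with singular solutions of
\begin{equation}\label{sys}
\left\{\begin{aligned}
\pa_t u+u\cdot\nabla u-\mu\Delta u+\nabla\pi&=-\nabla\cdot(\nabla m\odot\nabla m)+\nabla\cdot(FF^{\sT})&&\text{in }\Omega,\\
\nabla\cdot u&=0&&\text{in }\Omega,\\
\pa_tF+u\cdot\nabla F-\kappa\Delta F&=(\nabla u)^{\sT}F&&\text{in }\Omega,\\
\pa_tm+u\cdot\nabla m&=\alpha h-\beta\,m\times h&&\text{in }\Omega,\\
|m|&=1&&\text{in }\Omega,\\
(u,F)&=(0,0)&&\text{on }\pa\Omega,
\end{aligned}\right.
\end{equation}
where $h=h(m)=\Delta m+|\nabla m|^2m$, and $\mu,\kappa,\alpha>0$ and $\beta\in\bR$ are constants. On $\pa\Omega$ we impose either
\[
\text{(N)}\quad\pa_\nu m=0,\qquad\text{or}\qquad\text{(D)}\quad m=g,\ \text{ with a given } g\in C^\infty(\pa\Omega;\bS^2).
\]
The unknowns are
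\begin{enumerate}
\item the velocity $u$ and the pressure $\pi$ of an incompressible viscous fluid;
\item the deformation tensor $F$, with values in $\bR^{3\times3}$;
\item the magnetization $m$, which obeys a convected Landau--Lifshitz--Gilbert (LLG) equation.
\end{enumerate}
This is the model of Du, Shao and Simonett \cite{DSS23,DSS} with constant coefficients. The temperature in \cite{DSS} can then be found afterwards, see Remark~\ref{rem:heat}. For $F=0$ and $\beta=0$ one obtains the simplified Ericksen--Leslie system, which Lin \cite{Lin89} proposed in order to study defects in flowing nematic liquid crystals.

Strong solutions, their stability and their long-time behavior are studied in \cite{DSS23,DSS,HNPS16}, and without diffusion of $F$ in \cite{SS26}. In all these works $m$ is continuous. This excludes the most characteristic states of such materials. By \cite{SU,BCL86}, a minimizer of
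\[
E(m)=\frac12\int_\Omega|\nabla m|^2\,dx
\]
subject to (D) is smooth except at finitely many points $a_j$, near which it is asymptotic to a \emph{hedgehog}
\[
R_j\frac{x-a_j}{|x-a_j|},\qquad R_j\in O(3).
\]
In magnetism these defects are called Bloch points. If $\deg g\neq0$, as for a droplet with normal anchoring, there is no continuous $m$ at all. It is therefore a basic question whether \eqref{sys} determines the evolution of a state with defects, and how the defects move. We give the following answers.

\begin{itemize}
\item \emph{Well-posedness} (Theorem~\ref{thm:local}). Let $u_0,F_0\in H^1_0$ with $\nabla\cdot u_0=0$, and let $m_0$ differ from a finite sum of hedgehogs by an $H^2$-function. Then there is a unique local solution with moving hedgehogs. It satisfies \eqref{sys} across the defects in the sense of distributions, it obeys the energy identity, and the paths $a_j(t)$ are real analytic.
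\item \emph{Law of motion} (Theorem~\ref{thm:motion}). We have $a_j'(t)=u(t,a_j(t))$. More precisely,
\[
|u(t,x)-a_j'(t)|\le C|x-a_j(t)|^\gamma\quad\text{for all }\gamma<\gamma_*,
\]
where $\gamma_*\in(0,1)$ is determined by an explicit cubic equation. If $\mu=\alpha=1$ and $\beta=0$, then $\gamma_*\approx0.24$.
\item \emph{Global dynamics} (Theorem~\ref{thm:stab}). For every $\Omega$ and $g$, every minimizer of $E$ is stable. Solutions starting near it keep their defects for all time and converge to a minimizer.
\end{itemize}

To our knowledge, no well-posedness theorem with moving point defects was available, even for the harmonic map heat flow into $\bS^2$. The weak solutions of Lin and Wang \cite{LW16} take values in a hemisphere, which rules out hedgehogs. Those of Kortum and Wang \cite{KW24} are axisymmetric. Neither they nor the dissipative solutions of \cite{KS} are known to be unique in the presence of defects, or to have defect trajectories. Without the fluid, weak solutions with point singularities are in general not unique \cite{Cor90,AS92,BDP03}. The motion of hedgehogs was studied formally in \cite{PR92}, and viscosity-dependent exponents near a moving planar disclination were predicted in \cite{KLM02}.

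The closest rigorous work concerns the perturbation of singular harmonic maps \cite{HL89,HM92,Li26}, and Lagrangian mean curvature flow with moving conical points \cite{Beh11}. We borrow from this circle of ideas the principle that the positions of the singularities compensate for a cokernel. Three difficulties are specific to the present problem.
\begin{itemize}
\item An infinitesimal translation of a hedgehog has infinite energy. The Friedrichs extension of the Jacobi operator is thus the wrong linearization. We use another self-adjoint extension, whose domain contains the translations and omits the conformal distortions of the core.
\item The coupling of $u$ and $m$ is scale invariant at a defect. The linearized system is not triangular, and it has to be estimated as a whole.
\item In a frame attached to the defects the velocities $a_j'$ enter the equations. They are unbounded functionals of the time derivative in the natural base space. We control them by maximal regularity in an interpolation space, using coordinates in which the terms that multiply $a_j'$ contain no translation mode.
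\end{itemize}

The results have three limitations. The coefficients do not depend on the temperature. Uniqueness is proved among the solutions of Definition~\ref{def:sol}, not among all weak solutions. Finally, we do not continue solutions through the collision or creation of defects; finite-time breakdown is known to occur already for smooth data \cite{HLLW16}.

Section~\ref{sec:defects} introduces the states with defects, and Section~\ref{sec:setting} turns \eqref{sys} into an evolution equation in fixed spaces. The linear theory is developed in Section~\ref{sec:linear}. The three main theorems are proved in Sections~\ref{sec:local}--\ref{sec:stab}. Appendix~\ref{app:A} recalls elliptic theory in weighted spaces, and Appendix~\ref{app:B} treats the nonlinearities.

\medskip\noindent
\textbf{Notation:} Repeated indices are summed, $[\nabla u]_{ik}=\pa_iu_k$, and $[\nabla m\odot\nabla m]_{ik}=\pa_im\cdot\pa_km$. We write $\hx=x/|x|$, and $P_n=I-n\otimes n$ for a unit vector $n$. The $L_q$-norm is $\|\cdot\|_q$ and the $L_2$-inner product is $(\cdot|\cdot)$. The space $H^1_{0,\sigma}$ of solenoidal fields in $H^1_0$ has dual $H^{-1}_\sigma$. The Stokes operator between them is $\sS$, and $P_H$ is the Helmholtz projection. For $\eta\in\bR^3$, $\sM(\eta)$ is the matrix of $\eta\times\cdot$, and $e^\eta:=\exp\sM(\eta)$. For any derivative $\pa$,
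\[
e^{-\eta}\pa e^\eta=\sM(G(\eta)\pa\eta),\qquad G(\eta):=\int_0^1e^{-s\eta}\,ds .
\]
The letter $\Phi$ stands for nondecreasing functions with $\Phi(0+)=0$.

\section{Point defects and equilibria}\label{sec:defects}

Given finitely many points of $\Omega$, let $r$ be the distance to them, and let $H^2_\circ$ consist of the $H^2$-functions that vanish at these points. We recall Hardy's inequalities
\begin{equation}\label{hardy}
\|w/r\|_2\le C\|w\|_{H^1}\quad(w\in H^1),\qquad \|w/r^2\|_2\le C\|w\|_{H^2}\quad(w\in H^2_\circ).
\end{equation}
Functions vanishing near the points are dense in $H^1$, $H^1_0$ and $H^2_\circ$. They are also dense in $H^1_{0,\sigma}$, as one sees by cutting off a local vector potential that vanishes at the point.

Let $\cD_N$ be the set of maps $m:\Omega\to\bS^2$ that satisfy the boundary condition and for which there are distinct $a_1,\dots,a_N\in\Omega$ and $R_1,\dots,R_N\in O(3)$ with
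\[
m^\reg:=m-\sum_{j=1}^NR_j\frac{x-a_j}{|x-a_j|}\in H^2(\Omega;\bR^3).
\]
Convergence in $\cD_N$ means convergence of $a_j$, of $R_j$, and of $m^\reg$ in $H^2$, for a suitable labeling. The state space is $\cS_N=H^1_{0,\sigma}\times H^1_0\times\cD_N$. The \emph{size} of $m$, and that of $U=(u,F,m)$, are
\[
[m]=\|m^\reg\|_{H^2}+\sum_{i\ne j}\frac1{|a_i-a_j|}+\sum_j\frac1{\operatorname{dist}(a_j,\pa\Omega)},\qquad [U]=\|u\|_{H^1}+\|F\|_{H^1}+[m].
\]

\begin{definition}\label{def:sol}
A \emph{solution with $N$ defects} is a continuous curve $U:[0,T)\to\cS_N$ with the following properties for $t>0$.
\begin{enumerate}
\item[(i)] Away from the curves $x=a_j(t)$, $U$ is smooth up to $\pa\Omega$ and solves \eqref{sys} with some pressure.
\item[(ii)] The functions $a_j,R_j$ are $C^1$. Locally in $t$ there is a ball $B$ about $0$ such that the curve $t\mapsto(u,F,m^\reg)(t,a_j(t)+\cdot)$ is $C^1$ in $H^1(B)\times H^1(B)\times H^2(B)$.
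\end{enumerate}
\end{definition}

No equation for $a_j$ is imposed. Its role is played by the requirement that the singularity remains a rigid hedgehog. Such a singularity exerts no point force, as we now show.

\begin{lemma}\label{lem:stress}
If $m\in\cD_N$, then $h(m)\in L_2$, and $S=\nabla m\odot\nabla m-\frac12|\nabla m|^2I$ satisfies
\[
\int_\Omega S:\nabla\varphi\,dx=-(\varphi\cdot\nabla m\,|\,h),\qquad\varphi\in C_c^\infty(\Omega;\bR^3).
\]
\end{lemma}
\begin{proof}
Near $a_j=0$ write $m=R_j\hx+w$ with $w\in H^2$. The constraint $|m|=1$ forces $w(0)=0$. By \eqref{hardy},
\[
h=\Delta w+2r^{-2}w+\big(2\nabla(R_j\hx):\nabla w+|\nabla w|^2\big)m\in L_2.
\]
Away from the defects, $\pa_kS_{ki}=\pa_im\cdot h$. On $\pa B_\varepsilon$ we have $S\hx=-\varepsilon^{-2}\hx+O(|\nabla w|/r+|\nabla w|^2)$. The integral of the first term against $\varphi$ is $O(\varepsilon)$. The integral of the remainder tends to zero along a sequence $\varepsilon\to0$, because $r^{-1}(|\nabla w|/r+|\nabla w|^2)\in L_1$. Integration by parts outside these balls proves the claim.
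\end{proof}

A state $(0,0,m)\in\cS_N$ with $h(m)=0$ is an equilibrium. The next result shows that our state spaces contain all equilibria of least energy.

\begin{proposition}\label{prop:min}
Every minimizer of $E$ among the maps in $H^1(\Omega;\bS^2)$ with trace $g$ belongs to some $\cD_N$.
\end{proposition}
\begin{proof}
By \cite{SU}, a minimizer $m$ is smooth in $\overline\Omega$ except at finitely many interior points. Let $0$ be one of them. The tangent map there is $R\hx$ with $R\in O(3)$ by \cite{BCL86}. By \cite{Sim83,GW89} there is $\sigma>0$ with
\[
|m-R\hx|+r|\nabla(m-R\hx)|\le Cr^\sigma.
\]
We may take $R=I$ and write $m=\sqrt{1-|y|^2}\,\hx+y$ near $0$, with $y\cdot\hx=0$. Applying $P_{\hx}$ to $h(m)=0$ gives $L_0y=O(r^{2\sigma-2})$, where $L_0$ is the operator \eqref{L0}. It has no exponent in $(0,3/2)$. Theorem~\ref{thm:K}, applied to a cutoff of $y$, shows that $y\in\cK^2_\delta$ near $0$ for all $\delta<\min\{2\sigma,3/2\}$. Interior estimates then give $|y|+r|\nabla y|\le Cr^\delta$. After finitely many repetitions we reach $\delta>1/2$. Hence $y\in H^2_\circ$, and so $m-\hx\in H^2$ near $0$.
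\end{proof}

\section{The functional analytic setting}\label{sec:setting}

A \emph{reference map} is a map $n\in\cD_N$ that is smooth away from its defects $b_j$ and equals $R_j(x-b_j)/|x-b_j|$ on disjoint balls $B_{3\rho}(b_j)\Subset\Omega$. Since $|\nabla^kn|\le Cr^{-k}$, multiplication by $n$ is bounded on $H^1$ and on $H^2_\circ$. Choose $\chi_j\in C_c^\infty(B_{2\rho}(b_j))$, radial about $b_j$ and equal to $1$ on $B_\rho(b_j)$. For $p=(p_j)\in\bR^{3N}$ put
\[
V_p=\sum_j\chi_jp_j,\qquad\Psi_p=\mathrm{id}+V_p,\qquad\tau_p=-V_p\cdot\nabla n .
\]
For small $p$, the map $\Psi_p$ is a diffeomorphism of $\overline\Omega$. The \emph{translation modes} $\tau_p$ behave like $1/r$.

Let $H^2_B$ consist of the $H^2$-functions with the homogeneous version of (N) or (D). We set
\begin{align*}
Z_0&=\{y\in L_2(\Omega;\bR^3):y\cdot n=0\},&Z_\reg&=(Z_0\cap H^2_\circ\cap H^2_B)\oplus\{V_\varpi\times n:\varpi\in\bR^{3N}\},\\
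Z_*&=Z_0\cap H^1,&Z_1&=Z_\reg\oplus\{\tau_p:p\in\bR^{3N}\},
\end{align*}
with the direct sum norms, and with $H^1_0$ in place of $H^1$ in case (D). Elements of $Z_1$ are always written $y=v+\tau_p$. Further,
\begin{align*}
X_0&=H^{-1}_\sigma\times H^{-1}\times Z_0,&X_1&=H^1_{0,\sigma}\times H^1_0\times Z_1,\\
X_*&=L_{2,\sigma}\times L_2\times Z_*,&W&=(X_0,X_1)_{1/2,\infty}.
\end{align*}
For $z=(\hat u,\hat F,v+\tau_p)\in X_1$ we define $\ell z=p$.

\subsection{Coordinates}
Let $\langle f\rangle_j(x)$ be the mean of $f$ over the sphere about $b_j$ through $x$. For $y\in Z_0$ set
\[
\omega(y)=\tfrac32\sum_j\chi_j\langle n\times y\rangle_j,\qquad\xi(y)=n\times(y-\omega(y)\times n),
\]
so that $(\omega(y)+\xi(y))\times n=y$. The map $(\omega,\xi)$ is bounded from $Z_0$ to $L_2$ and from $Z_*$ to $H^1$. Since $\langle n\rangle_j=0$ and $\langle P_n\rangle_j=\frac23I$, we have $\omega(V_\varpi\times n)=\sum_j\chi_j^2\varpi_j$ and
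\begin{equation}\label{lift}
\omega(\tau_p)=0,\qquad(\omega,\xi)\in\cL\big(Z_\reg,\ H^2_B\times(H^2_B\cap H^2_\circ)\big).
\end{equation}
Given $Q_0\in H^2(\Omega;SO(3))$ with $Q_0-I\in H^2_B$, we define the chart
\[
\Gamma(v+\tau_p)=(Qn)\circ\Psi_p^{-1},\qquad Q=Q_0\,e^{\omega(v)}e^{\xi(v)}.
\]
This is an element of $\cD_N$, with defects $b_j+p_j$ and matrices $Q(b_j)R_j$. Let $D$ be the Jacobian matrix of $\Psi_p$ and $J=\det D$. We call $z=(\hat u,\hat F,y)\in X_1$ the \emph{coordinates} of $(u,F,m)$ if
\[
u\circ\Psi_p=J^{-1}D\hat u,\qquad F\circ\Psi_p=\hat F,\qquad m=\Gamma(y).
\]
The first relation is the Piola transform, which is an automorphism of $H^1_{0,\sigma}$.

\begin{lemma}\label{lem:chart}
{\rm(a)} Let $m_k\in\cD_N$ have bounded size. Along a subsequence, $m_k\circ\Psi_{p_k}=Q_kn$ for one reference map $n$, where $p_k\to0$, the $Q_k$ are $SO(3)$-valued, and $Q_k-I$ is bounded in $H^2_B$. In particular, every $m\in\cD_N$ has the form $Q_0n$.

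{\rm(b)} There is a neighborhood of $0$ in $Z_1$, independent of $Q_0$, that $\Gamma$ maps homeomorphically onto a neighborhood of $Q_0n$ in $\cD_N$. In this neighborhood the coordinates of a solution are $C^1$ in $X_1$ for $t>0$.
\end{lemma}
\begin{proof}
(a) Along a subsequence, $a_{j,k}\to b_j$, $R_{j,k}\to R_j$, and $m_k^\reg$ converges weakly in $H^2$ and uniformly. This defines a limit $m\in\cD_N$. By cutting off, smoothing and projecting to $\bS^2$ we find a reference map with the same $b_j,R_j$ and $\|n-m\|_\infty<1/2$. In case (N) we take $n$ constant along normals near $\pa\Omega$.

Put $p_{j,k}=a_{j,k}-b_j$. Write $R_{j,k}=e^{\varpi_{j,k}}R_j$ with $\varpi_k\to0$, and let $n_k=e^{V_{\varpi_k}}n$. Then $d_k=m_k\circ\Psi_{p_k}-n_k$ is bounded in $H^2_\circ\cap H^2_B$, and $|d_k|<1$ for large $k$. The rotation
\[
O_k=I+\sM(n_k\times d_k)+\frac{\sM(n_k\times d_k)^2}{2-|d_k|^2/2}
\]
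takes $n_k$ to $n_k+d_k$. Hence $Q_k=O_ke^{V_{\varpi_k}}$ has the required properties.

(b) Every $m$ near $Q_0n$ has a unique representation
\begin{equation}\label{chart2}
m\circ\Psi_p=Q_0e^{V_\varpi}e^{n\times w}n
\end{equation}
with small $p$, $\varpi$ and $w\in Z_0\cap H^2_\circ\cap H^2_B$. Indeed, $p$ and $\varpi$ are read off from the positions and matrices of the defects, and then
\[
w=\frac{\arcsin|k|}{|k|}\,k,\qquad k=P_n\big(e^{-V_\varpi}Q_0^{\sT}(m\circ\Psi_p)-n\big)\in H^2_\circ.
\]
These formulas show that $m\mapsto(p,\varpi,w)$ is a local homeomorphism. They also show that $(\hat u,\hat F,p,\varpi,w)$ is $C^1$ along a solution, since $\Psi_p$ is a translation near $b_j$ and the solution is smooth elsewhere. In these variables $\Gamma$ is the map $(p,v)\mapsto(p,\varpi(v),w(v))$, which is analytic and independent of $Q_0$. Its derivative at $0$ is the decomposition $v=V_\varpi\times n+w$. The inverse function theorem applies.
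\end{proof}

\subsection{The transformed system}
Let $\Delta_p=g^{ik}\pa_i\pa_k+g^i\pa_i$ be the pull-back of $\Delta$ by $\Psi_p$. It equals $\Delta$ near the defects and near $\pa\Omega$. We put $N_i=Q^{\sT}\pa_i(Qn)=\pa_in+Q^{\sT}(\pa_iQ)n$ and
\begin{equation}\label{H}
H(y):=Q^{\sT}(h\circ\Psi_p)=P_n\big[\Delta_pn+Q^{\sT}(\Delta_pQ)n+2g^{ik}Q^{\sT}(\pa_iQ)\pa_kn\big].
\end{equation}
Along a curve we have $Q^{\sT}(\pa_tQ)n=M(v)v'$, where for $\dot y\in Z_0$
\[
M(v)\dot y=\big(e^{-\xi(v)}G(\omega(v))\,\omega(\dot y)+G(\xi(v))\,\xi(\dot y)\big)\times n,\qquad M(0)=I.
\]
With $\mathsf b=D^{-1}V_{p'}$ this gives
\begin{equation}\label{mt}
Q^{\sT}(\pa_tm)\circ\Psi_p=M(v)v'-\mathsf b_iN_i.
\end{equation}
Hence the equation for $m$ becomes
\begin{equation}\label{eq:y}
M(v)y'=(\alpha-\beta\sM(n))H(y)-J^{-1}\hat u_iN_i+\big[M(v)\tau_{p'}+\mathsf b_iN_i\big].
\end{equation}
Away from the defects, the momentum equation reads
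\begin{equation}\label{eq:u}
(\pa_tu|\varphi)+\mu(\nabla u|\nabla\varphi)+(FF^{\sT}-u\otimes u\,|\,\nabla\varphi)+(\varphi\cdot\nabla m\,|\,h)=0
\end{equation}
for solenoidal $\varphi$. If the coordinates are $C^1$ in $X_1$, every term is continuous in $\varphi\in H^1_{0,\sigma}$ by \eqref{hardy}. By density, \eqref{eq:u} then holds for all such $\varphi$. In the same way, the equation for $F$ holds in $H^{-1}(\Omega)$.

The principal part of the system is built from the operators
\[
Ly=-P_n\Delta y-|\nabla n|^2y,\qquad\sC\hat u=\hat u\cdot\nabla n,
\]
where $Ly$ is computed pointwise off the defects. Near $b_j$ the operator $L$ annihilates $V_\varpi\times n$ and $\tau_p$, see Appendix~\ref{app:A}. Thus $L\in\cL(Z_1,Z_0)$, and $\sC\in\cL(H^1_{0,\sigma},Z_0)$ by \eqref{hardy}. We set
\[
\sA_\sharp(\hat u,\hat F,y)=\big(\mu\sS\hat u-\sC^*Ly,\ -\kappa\Delta\hat F,\ (\alpha-\beta\sM(n))Ly+\sC\hat u\big).
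\]
Finally, let $Y$ be the completion of $X_1$ in the norm
\[
|z|_Y=\|\hat u\|_3+\|\hat F\|_3+|y|_Y,\qquad|y|_Y=|p|+\|(\omega,\xi)(v)\|_\infty+\|\nabla(\omega,\xi)(v)\|_3 .
\]
The embedding of $X_1$ into $Y$ is compact. The following proposition is proved in Appendix~\ref{app:B}. Holomorphy refers to the complexified spaces.

\begin{proposition}\label{prop:structure}
There is $\delta_1=\delta_1(n)>0$ such that, for $C^1$-curves in $X_1$ with $|y|_Y<\delta_1$, the system is equivalent to
\begin{equation}\label{abstract}
z'+\sA(z)z=\sF(z)+\sB(z)\,\ell z'+\sK(\ell z)z'.
\end{equation}
The maps have the following properties, with bounds that are uniform for $Q_0$ bounded in $H^2$.
\begin{enumerate}
\item[\rm(a)] $(\sA,\sF):\{z\in Y:|y|_Y<\delta_1\}\to\cL(X_1,X_0)\times X_0$ is holomorphic and bounded on bounded sets.
\item[\rm(b)] $\sB:\{z\in X_1:|y|_Y<\delta_1\}\to\cL(\bR^{3N},X_*)$ is holomorphic and bounded on bounded sets.
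\item[\rm(c)] $\sK(p)\in\cL(W)$ is holomorphic in $p$ and acts on the velocity component only, and $\sK(0)=0$.
\item[\rm(d)] For $(\hat u,\hat F,0)\in X_1$, the operator $\sA(\hat u,\hat F,0)-\sA_\sharp\in\cL(X_1,X_0)$ is compact. It depends continuously on $(\hat u,\hat F,Q_0)$ in the norm of $L_3\times L_3\times(L_\infty\cap W^1_3)$.
\end{enumerate}
\end{proposition}

\section{Linearized problems}\label{sec:linear}

\begin{proposition}\label{prop:L}
{\rm(a)} The operator $L$ with domain $Z_1$ is self-adjoint in $Z_0$ and bounded below.

{\rm(b)} The map $\ell$ extends to $W$, with $|\ell z|\le C\|z\|_{X_0}^{1/2}\|z\|_W^{1/2}$. Moreover, $X_*\hookrightarrow W$ and $\ell=0$ on $X_*$.
\end{proposition}
\begin{proof}
(a) Consider the form $\mathfrak a(y)=\int_\Omega(|\nabla y|^2-|\nabla n|^2|y|^2)\,dx$ on $Z_*$. On $B_{3\rho}(b_j)$ we may assume $b_j=0$ and $R_j=I$, so that $L=L_0$. As $\cJ\ge0$ in \eqref{L0}, this ball contributes at least $\int|\pa_ry|^2$ to $\mathfrak a(y)$. The radial Hardy inequality bounds $\int|y|^2/r^2$ by $C\int(|\pa_ry|^2+|y|^2)$. Hence $\mathfrak a(y)+c\|y\|_2^2$ is equivalent to $\|y\|^2_{H^1}$ for large $c$. If $Z_F$ denotes the domain of the operator associated with $\mathfrak a$, then $L+c:Z_F\to Z_0$ is bijective.

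Let $y\in Z_F$. Away from the defects $y$ is in $H^2$ and satisfies the boundary condition. Interior estimates on dyadic shells give $\chi_jy\in\cK^2_{-1/2}$, while $L_0(\chi_jy)\in L_2$. The only exponent of $L_0$ in $[-1/2,1/2]$ is $0$. By Theorem~\ref{thm:K}, $y$ is near $b_j$ the sum of an $H^2_\circ$-function and an element of $\ker\cJ$. Conversely, such sums lie in $H^1$ and have $Ly\in L_2$. Therefore
\[
Z_F=Z_\reg\oplus\{P_nV_\varpi:\varpi\in\bR^{3N}\}.
\]
So $Z_\reg$ has codimension $3N$ both in $Z_F$ and in $Z_1$. It follows that $L+c:Z_1\to Z_0$ is Fredholm of index zero. Since $Z_1$ embeds compactly into $Z_0$, the same is true of $L+\lambda$ for every $\lambda\in\mathbb C$.

We claim that $(Ly|\tilde y)=(y|L\tilde y)$ on $Z_1$. This is clear if one of the two fields vanishes near the defects, and by density it holds if one of them lies in $H^2_\circ$. It remains to consider fields which near $b_j=0$ have the form $y=e\times\hx+r^{-1}P_{\hx}f$ and $\tilde y=\tilde e\times\hx+r^{-1}P_{\hx}\tilde f$, with constant vectors $e,f,\tilde e,\tilde f$. The boundary term on a small sphere is then
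\[
r^2\int_{\bS^2}(\pa_ry\cdot\tilde y-y\cdot\pa_r\tilde y)=\int_{\bS^2}\big((e\times\hx)\cdot\tilde f-(\tilde e\times\hx)\cdot f\big)=0 .
\]
Thus $L\pm i$ are injective, hence onto, and $L$ is self-adjoint. It is bounded below on $Z_\reg$, which has finite codimension in $Z_1$. By the min-max principle it is bounded below.

(b) Write $y=w+V_\varpi\times n+\tau_p$ with $w\in H^2_\circ$. For $s\le\rho$, the last two terms are orthogonal in $L_2(B_s(b_j))$, and the norm of $\tau_p$ there is a constant times $s^{1/2}|p_j|$. By \eqref{hardy},
\[
s^{1/2}|p|\le C\big(\|y\|_{Z_0}+s^2\|y\|_{Z_1}\big).
\]
Optimizing in $s$ gives $|p|\le C\|y\|_{Z_0}^{3/4}\|y\|_{Z_1}^{1/4}$. Hence $\ell$ extends continuously to $(X_0,X_1)_{1/4,1}=(X_0,W)_{1/2,1}$, and the inequality follows. By (a), $(Z_0,Z_1)_{1/2,2}$ is the form domain of $L$. On $Z_\reg\subset Z_F$ its norm is equivalent to the $H^1$-norm. Since $Z_\reg$ is dense in $Z_*$ and $\ell$ vanishes on $Z_\reg$, the last two assertions follow.
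\end{proof}

\begin{proposition}\label{prop:gen}
If $A-\sA_\sharp\in\cL(X_1,X_0)$ is compact, then $-A$, with domain $X_1$, generates a strongly continuous analytic semigroup on $X_0$.
\end{proposition}
\begin{proof}
Since $X_1$ is reflexive, compact perturbations have relative bound zero. So it suffices to treat the operator $A$ obtained from $\sA_\sharp$ by replacing $L$ with $L_c=L+c\ge1$. The operator $\Lambda=\operatorname{diag}(\sS,-\Delta,L_c)$ is positive and self-adjoint in $X_0$, with domain $X_1$. In $(Az|\Lambda z)_{X_0}$ the coupling terms give $(\sC\hat u|L_cy)-(L_cy|\sC\hat u)$. This is purely imaginary, and so is the term containing $\beta$. Therefore
\[
\operatorname{Re}(Az|\Lambda z)_{X_0}=\mu\|\nabla\hat u\|_2^2+\kappa\|\nabla\hat F\|_2^2+\alpha\|L_cy\|_2^2\ge\min\{\mu,\kappa,\alpha\}\|\Lambda z\|_{X_0}^2 .
\]
For $\operatorname{Re}\lambda\ge0$ we conclude that $\|z\|_{X_1}+|\lambda|\|z\|_{X_0}\le C\|(\lambda+A)z\|_{X_0}$. The same bound holds for $(1-s)\Lambda+sA$, $0\le s\le1$. By the method of continuity, $\lambda+A$ is onto.
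\end{proof}

Let $T\le1$. For functions on $(0,T]$ with values in a Banach space $X$ we put
\[
\hn f_X=\sup_t\|f(t)\|_X+\sup_{0<s<t}\frac{s^{1/2}\|f(t)-f(s)\|_X}{(t-s)^{1/2}} .
\]
Let $\bE_T$ be the space of absolutely continuous $z:[0,T]\to X_0$ with finite norm
\[
\|z\|_{\bE_T}=\hn z_{X_1}+\operatorname*{ess\,sup}_t\big(t^{1/2}\|z'(t)\|_W+t^{1/4}|\ell z'(t)|\big).
\]
The bound on $z'$ gives $\hn{z-z(0)}_{X_0}\le CT^{1/2}\|z\|_{\bE_T}$. By compactness and reflexivity, $|z|_Y\le\varepsilon\|z\|_{X_1}+C_\varepsilon\|z\|_{X_0}$ for every $\varepsilon>0$. Hence
\begin{equation}\label{small}
\hn{z-z(0)}_Y\le\Phi(T)\|z\|_{\bE_T}.
\end{equation}
The next result combines the two kinds of H\"older maximal regularity in \cite[Chapter 4]{Lun95}. The additional point is the better weight $t^{1/4}$ for $\ell z'$.

\begin{proposition}\label{prop:MR}
Let $A$ be as in Proposition~\ref{prop:gen} and let $z_0\in X_1$. Suppose that $f_2$ is measurable in $X_0$, that $\ell f_2=0$, and that
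\[
\mathcal N:=\|z_0\|_{X_1}+\hn{f_1}_{X_0}+\operatorname*{ess\,sup}_t\,t^{1/2}\|f_2(t)\|_W<\infty.
\]
Then the solution of $z'+Az=f_1+f_2$, $z(0)=z_0$, satisfies $\|z\|_{\bE_T}\le C\mathcal N$. The constant is independent of $T\le1$, and it is uniform when $A$ ranges over a compact set of such operators.
\end{proposition}
\begin{proof}
Let $\mathcal N=1$; unmarked norms are those of $X_0$. We use the standard facts, see \cite[Section 2.2]{Lun95}, that $\|w\|_W$ is equivalent to $\|w\|+\sup_{\tau\le1}\tau^{1/2}\|Ae^{-\tau A}w\|$ and that $\|(e^{-\tau A}-I)w\|\le C\tau^{1/2}\|w\|_W$. All constants are locally uniform in $A$.

Put $k=f_1-Az$, so that $z'=k+f_2$. For $0\le s<t$, variation of constants gives
\begin{equation}\label{voc}
k(t)=e^{-(t-s)A}\big(f_1(t)-Az(s)\big)+\int_s^tAe^{-(t-\sigma)A}\big(f_1(t)-f_1(\sigma)-f_2(\sigma)\big)\,d\sigma .
\end{equation}
The integrand is bounded by $C(t-\sigma)^{-1/2}\sigma^{-1/2}$. Taking $s=0$ we obtain $\|k(t)\|\le C$, and also
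\[
\|Ae^{-\tau A}k(t)\|\le\frac C{t+\tau}+C\int_0^t(t-\sigma+\tau)^{-3/2}\sigma^{-1/2}\,d\sigma\le C\tau^{-1/2}t^{-1/2}.
\]
Thus $\|k(t)\|_W\le Ct^{-1/2}$. For $s>0$ we insert $-Az(s)=k(s)-f_1(s)$ in \eqref{voc} and find $\|k(t)-k(s)\|\le C(t-s)^{1/2}s^{-1/2}$. These estimates bound $\hn z_{X_1}$ and $t^{1/2}\|z'\|_W$. Finally, $\ell z'=\ell k$, and $|\ell k(t)|\le Ct^{-1/4}$ by Proposition~\ref{prop:L}(b).
\end{proof}

\section{Local well-posedness}\label{sec:local}

\begin{proposition}\label{prop:abstract}
Given a reference map $n$ and $R\ge1$, there are $\delta,T_0,C_0>0$ with the following property. Let $\|Q_0\|_{H^2}\le R$, and let $z^0=(\hat u^0,\hat F^0,0)$ satisfy $\|z^0\|_{X_1}\le R$. Then for every $z_0$ with $\|z_0-z^0\|_{X_1}\le\delta$, equation \eqref{abstract} has a solution $z(\cdot\,;z_0)\in\bE_{T_0}$ with initial value $z_0$. Moreover:
\begin{enumerate}
\item[\rm(a)] $\|z(\cdot\,;z_0)-z(\cdot\,;\tilde z_0)\|_{\bE_{T_0}}\le C_0\|z_0-\tilde z_0\|_{X_1}$ for any two such initial values;
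\item[\rm(b)] every solution in some $\bE_T$ with initial value $z_0$ equals $z(\cdot\,;z_0)$ for small times;
\item[\rm(c)] $z(\cdot\,;z_0):(0,T_0)\to X_1$ is real analytic, and $z(\cdot\,;z^0)$ is continuous in $X_1$ at $t=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $A=\sA(z^0)$. By Proposition~\ref{prop:structure}(d), these operators form a compact set to which Proposition~\ref{prop:MR} applies. Consider $z\in\bE_T$ with $\|z\|_{\bE_T}\le R_1$ and $\|z(0)-z^0\|_{X_1}\le\delta$. For $\lambda\in\mathbb C$ with $|\lambda-1|<\delta$, let $\cT z$ be the solution of the linear problem with initial value $z(0)$ and
\[
f_1=(A-\lambda\sA(z))z+\lambda\sF(z),\qquad f_2=\sB(z)\,\ell z'+\sK(\ell z)z'.
\]
Propositions~\ref{prop:structure}(b),(c) and~\ref{prop:L}(b) show that $f_2$ takes values in $W$ and that $\ell f_2=0$.

In what follows, $C$ depends only on $n$ and $R$, while $C_1$ may also depend on $R_1$. By \eqref{small}, $\hn{z-z^0}_Y\le C\delta+\Phi(T)R_1$, and we make this smaller than $\delta_1/2$. Cauchy's estimates bound the first two derivatives of $\sA$ and $\sF$. So for two such curves
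\[
\hn{\sA(z)-\sA(\tilde z)}_{\cL(X_1,X_0)}+\hn{\sF(z)-\sF(\tilde z)}_{X_0}+\sup_t\|\sK(\ell z)-\sK(\ell\tilde z)\|_{\cL(W)}\le C\hn{z-\tilde z}_Y .
\]
This applies in particular to $\tilde z\equiv z^0$. The term with $\sB$ is small because of the weight of $\ell z'$:
\[
t^{1/2}\|\sB(z)\ell z'-\sB(\tilde z)\ell\tilde z'\|_W\le C_1T^{1/4}\|z-\tilde z\|_{\bE_T}.
\]
As $\hn\cdot$ is submultiplicative, Proposition~\ref{prop:MR} and \eqref{small} yield
\begin{align*}
\|\cT z\|_{\bE_T}&\le C(1+\delta R_1)+C_1\Phi(T),\\
\|\cT z-\cT\tilde z\|_{\bE_T}&\le(C\delta+C_1\Phi(T))\|z-\tilde z\|_{\bE_T}+C_1\|z(0)-\tilde z(0)\|_{X_1}.
\end{align*}
We may assume $C\ge R+1$. Choose first $\delta$ so small that $C\delta\le\min\{1,\delta_1\}/4$, then $R_1=2C$, and then $T=T_0$ small. For each initial value, $\cT$ is now a contraction of the ball of radius $R_1$. Its fixed point $z_\lambda$ solves \eqref{abstract} when $\lambda=1$, and (a) follows. Since $\delta$ does not depend on $R_1$, the same argument with larger $R_1$ and smaller $T$ proves (b).

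For (c) we use the parameter trick of \cite{Ang90}. The iterates of $\cT$ starting from the constant curve $z_0$ are holomorphic in $\lambda$ and converge uniformly. So $\lambda\mapsto z_\lambda(t)\in X_1$ is holomorphic. For real $\lambda\in(1-\delta,1]$, the curve $z_1(\lambda\,\cdot)$ is a fixed point in the same ball. Hence $z_1(\lambda t)=z_\lambda(t)$, and $z_1$ is analytic.

Finally let $z_0=z^0$ and $\lambda=1$. On $(0,t]$, the norms of $f_1-\sF(z^0)$ and $f_2$ in Proposition~\ref{prop:MR} are at most $\Phi(t)$. So $z_1$ differs by $o(1)$ in $X_1$, as $t\to0$, from the solution of $z'+Az=\sF(z^0)$, $z(0)=z^0$. The latter is continuous in $X_1$.
\end{proof}

For $U=(u,F,m)$ let $\sE(U)=\frac12\|u\|_2^2+\frac12\|F\|_2^2+E(m)$.

\begin{theorem}[Well-posedness with point defects]\label{thm:local}
Let $N\ge0$ and $U_0\in\cS_N$.
\begin{enumerate}
\item[\rm(a)] There is a unique maximal solution $U:[0,T_+)\to\cS_N$ with $N$ defects and $U(0)=U_0$. It depends continuously on $U_0$, uniformly on compact subintervals of $[0,T_+)$.
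\item[\rm(b)] The positions $a_j$ and the matrices $R_j$ are real analytic on $(0,T_+)$.
\item[\rm(c)] If $T_+<\infty$, then $[U(t)]\to\infty$ as $t\to T_+$.
\item[\rm(d)] $U$ solves \eqref{sys} in the sense of distributions in all of $(0,T_+)\times\Omega$, and
\begin{equation}\label{energy}
\frac d{dt}\sE(U)=-\mu\|\nabla u\|_2^2-\kappa\|\nabla F\|_2^2-\alpha\|h\|_2^2 .
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
(a), (b) We first check that every curve $z(\cdot\,;z_0)$ from Proposition~\ref{prop:abstract} has properties (i) and (ii) of Definition~\ref{def:sol} on $(0,T_0)$. Property (ii) follows from analyticity. For (i), note that $(\hat u,\hat F,Qn)$ is smooth in $t$ with values in $H^1\times H^1\times H^2$ away from the $b_j$. There the system is an elliptic system of Stokes and Laplace type with smooth coefficients. For $m$ this follows from
\begin{equation}\label{h}
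h=\frac{\alpha+\beta\sM(m)}{\alpha^2+\beta^2}\,(\pa_tm+u\cdot\nabla m).
\end{equation}
The right-hand sides and all their time derivatives lie locally in $L_{3/2}\times L_{3/2}\times L_3$. Elliptic regularity puts them next in $L_q$ for $q<3$, and then for all $q<\infty$. Schauder theory gives smoothness up to $\pa\Omega$.

By Lemma~\ref{lem:chart}(a), $U_0$ has coordinates $z^0$ in some chart. So $z(\cdot\,;z^0)$ provides a solution.

Next we decrease $\delta$ so that Lemma~\ref{lem:chart}(b) applies within distance $\delta$ of $z^0$. Let $U$ be any solution whose coordinates $\tilde z$ satisfy $\|\tilde z(t_0)-z^0\|_{X_1}<\delta$ at some $t_0\ge0$. This inequality persists on an interval $[t_0,t_0+2T_1]$ with $T_1<T_0$. For $s\in(t_0,t_0+T_1)$ the curve $\tilde z(s+\cdot)$ is $C^1$ in $X_1$ on $[0,T_1]$, so it belongs to $\bE_{T_1}$. Proposition~\ref{prop:abstract}(b) and a connectedness argument give $\tilde z(s+t)=z(t;\tilde z(s))$ on $[0,T_1]$. Letting $s\to t_0$, we obtain $\tilde z(t_0+t)=z(t;\tilde z(t_0))$ from Proposition~\ref{prop:abstract}(a).

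This proves uniqueness. It also shows that the maximal solution exists on $[t_0,t_0+T_0)$ and is represented there by $z(\cdot\,;\tilde z(t_0))$. Analyticity and continuous dependence follow from Proposition~\ref{prop:abstract}, after covering a compact piece of the orbit by finitely many charts.

(c) Suppose that $[U(t_k)]$ is bounded for a sequence $t_k\to T_+<\infty$. By Lemma~\ref{lem:chart}(a), along a subsequence $U(t_k)$ has coordinates $(\hat u_k,\hat F_k,\tau_{p_k})$ with $p_k\to0$, in charts with one reference map and bounded $Q_k$. The numbers $\delta$ and $T_0$ do not depend on $k$. Hence $T_+\ge t_k+T_0$ for large $k$, which is impossible.

(d) For $t>0$ the fields and their pointwise first derivatives are locally square integrable in space-time, and the defect curves have codimension three. So these derivatives are the distributional ones. The equations for $F$ and $m$ therefore hold across the defects. For the momentum equation, combine \eqref{eq:u} with Lemma~\ref{lem:stress}.

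The function $\cE(y):=E(\Gamma(y))=\frac12\int_\Omega Jg^{ik}N_i\cdot N_k\,dx$ is analytic in $y\in Z_1$. Its derivative is
\begin{equation}\label{dE}
\cE'(y)(\dot v+\tau_{\dot p})=-\int_\Omega JH(y)\cdot\big(M(v)\dot v-(D^{-1}V_{\dot p})_iN_i\big)\,dx .
\end{equation}
Indeed, $\dot v$ produces a bounded tangential $H^1$-variation of $m$, for which we can integrate by parts. The parameter $\dot p$ produces the inner variation along $\varphi=V_{\dot p}\circ\Psi_p^{-1}$. It changes $E$ at the rate $-\int S:\nabla\varphi$, and Lemma~\ref{lem:stress} applies. By \eqref{mt} and \eqref{dE},
\[
\frac d{dt}E(m)=-(h|\pa_tm)=-\alpha\|h\|_2^2+(u\cdot\nabla m|h).
\]
We add \eqref{eq:u} with $\varphi=u$, and the equation for $F$ tested with $F$. This gives \eqref{energy}.
\end{proof}

\section{The law of motion}\label{sec:motion}

Put
\[
c_1=\frac\alpha{\mu(\alpha^2+\beta^2)},\qquad c_2=\frac\beta{\mu(\alpha^2+\beta^2)},
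\]
and consider the cubic equation
\begin{equation}\label{cubic}
\big(s^2+(2+c_1)s-8\big)(s+c_1)+c_2^2\,s=0 .
\end{equation}
Its left side is negative at $0$ and positive at $2$, so there is a root $s_*\in(0,2)$. The other two roots have positive product and negative sum, and therefore negative real parts. We define $\gamma_*\in(0,1)$ by
\[
(1-\gamma_*)(2+\gamma_*)=s_* .
\]

\begin{theorem}[Defects move with the fluid]\label{thm:motion}
Let $U$ be a solution with $N$ defects and let $0<\gamma<\gamma_*$. Then, locally uniformly in $t\in(0,T_+)$,
\[
|u(t,x)-a_j'(t)|\le C|x-a_j(t)|^\gamma,\qquad x\in\Omega.
\]
In particular $u(t)$ is continuous, and $a_j'(t)=u(t,a_j(t))$. Moreover, for some $q>3$, the $L_q$-norms of $\nabla u$, $\nabla F$ and $h$ are locally bounded on $(0,T_+)$.
\end{theorem}
\begin{proof}
\emph{Step 1: the equation at a defect.} Fix $t>0$, take $a_j(t)$ as the origin, and work in a small ball. A dot denotes the time derivative in the frame of the defect. We have $m=O\hx$ with an $O(3)$-valued $O\in H^2$. Also $\dot m\in L_\infty$ and $\dot u,\dot F\in H^1$. These bounds, and hence all that follow, are locally uniform in $t$. Put $w=u-a_j'$.

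The right side of $\kappa\Delta F=\dot F+w\cdot\nabla F-(\nabla u)^{\sT}F$ lies in $L_{3/2}$, so $F\in W^2_{3/2}$. The right side then lies in $L_q$ for all $q<2$, so $F$ is bounded. It follows that $F\in H^2$.

We have $\pa_tm+u\cdot\nabla m=\dot m+w\cdot\nabla m$ and $O^{\sT}(w\cdot\nabla m)=r^{-1}P_{\hx}w+O^{\sT}(w\cdot\nabla O)\hx$. By \eqref{h},
\begin{equation}\label{hlocal}
\Big|O^{\sT}h-\frac{\alpha P_{\hx}w\pm\beta\,\hx\times w}{(\alpha^2+\beta^2)\,r}\Big|\le C(1+|\nabla O||w|),
\end{equation}
where the sign is that of $\det O$. Only $c_2^2$ will matter, so we take the plus sign. Inserting \eqref{hlocal} into \eqref{eq:u}, we find a pressure $\tilde\pi\in L_2$ with
\begin{equation}\label{brink}
-\Delta w+\nabla\tilde\pi+r^{-2}\big(c_1P_{\hx}w+c_2\,\hx\times w\big)=f,\qquad\nabla\cdot w=0 .
\end{equation}
Here $|f|\le C(f_0+|w|f_1)$, where
\[
f_0=r^{-1}+|\nabla O|+|\dot u|+|F||\nabla F|,\qquad f_1=r^{-1}|\nabla O|+|\nabla O|^2+|\nabla w|\in L_2 .
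\]
Since $f_0-r^{-1}\in L_6$, we have $f_0\in\cK^0_{\delta-2}$ near $0$ for every $\delta<1$.

\emph{Step 2: the exponents.} We claim that $\gamma_*$ is the only exponent of \eqref{brink} with $-1/2\le\operatorname{Re}\gamma<1$. In this strip $s:=(1-\gamma)(2+\gamma)$ has positive real part. The homogeneous system decouples along spherical harmonics $\psi$ of degree $l$. With $\lambda=l(l+1)$ and
\[
w=r^\gamma\big(A\psi\hx+B\nabla_{\bS^2}\psi+C\,\hx\times\nabla_{\bS^2}\psi\big),\qquad\tilde\pi=\Pi\,r^{\gamma-1}\psi,
\]
it reads
\begin{align*}
(\gamma+2)A&=\lambda B,&(\gamma-1)\Pi&=-(s+\lambda)A+2\lambda B,\\
(s+\lambda-2+c_1)C&=-c_2B,&\Pi&=(2-s-\lambda-c_1)B+2A+c_2C .
\end{align*}
For $l=0$ only the first line is present, and it gives $A=\Pi=0$. For $l\ge1$ a nontrivial solution has $B\ne0$, so we may take $B=\gamma+2$ and $A=\lambda$. Eliminating $C$ and $\Pi$ yields
\[
s+2\lambda-2+\frac{\lambda(\lambda-6)}s+c_1+\frac{c_2^2}{s+\lambda-2+c_1}=0 .
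\]
If $l\ge2$, then $\lambda\ge6$ and the left side has positive real part. If $l=1$, the equation is \eqref{cubic}. Thus $s=s_*$ and $\gamma=\gamma_*$.

\emph{Step 3: improving the weight.} The functions $w_\varepsilon=\varepsilon^{1/2}w(\varepsilon\,\cdot)$ are bounded in $H^1$ on the shell $\{1/4<r<4\}$. They solve \eqref{brink} with right-hand sides bounded by $(1+|w_\varepsilon|)k_\varepsilon$, where $k_\varepsilon$ is bounded in $L_2$. On smaller shells, interior Stokes estimates bound $w_\varepsilon$ first in $W^2_{3/2}\subset L_{12}$ and then in $W^2_{12/7}\subset L_\infty$. Hence $|w|\le Cr^{-1/2}$ and $rf\in L_2$. Summing the interior $H^2$-estimates over dyadic shells, we obtain
\begin{equation}\label{weight}
(w,\tilde\pi)\in\cK^2_\delta\times\cK^1_{\delta-1}\quad\text{near }0
\end{equation}
for $\delta=-1/2$.

If \eqref{weight} holds for some $\delta\in[-1/2,\gamma_*)$, then $|w|\le Cr^\delta$. So $f\in\cK^0_{\delta'-2}$ near $0$ whenever $\delta<\delta'\le\delta+1/2$ and $\delta'<\gamma_*$. We cut off $(w,\tilde\pi)$, which produces smooth errors supported away from $0$. By Step 2 and Theorem~\ref{thm:K}, \eqref{weight} holds for $\delta'$. Three such steps reach any $\delta<\gamma_*$, and this proves the pointwise estimate.

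Sobolev's inequality on dyadic shells now gives $\nabla w\in L_q$ if $q\le6$ and $q<3/(1-\gamma_*)$. The same holds for $h$ by \eqref{hlocal}, and $\nabla F\in L_6$ by Step 1.
\end{proof}

\begin{remark}\label{rem:heat}
With a constant heat conductivity $k>0$, the temperature in the model of \cite{DSS} solves
\[
\pa_t\theta+\nabla\cdot(\theta u)-k\Delta\theta=\mu|\nabla u|^2+\kappa|\nabla F|^2+\alpha|h|^2,\qquad\pa_\nu\theta=0 .
\]
On compact subintervals of $[0,T_+)$ the source is bounded in $L_1$ and $u$ is bounded in $L_6$. The $L_p$--$L_q$ estimates for the Neumann heat semigroup give a unique mild solution $\theta\in C([0,T_+);L_2)$ for each $\theta_0\in L_2$. By \eqref{energy}, the total energy $\sE(U)+\int_\Omega\theta\,dx$ is conserved. For $t>0$, Theorem~\ref{thm:motion} shows that $u$ is bounded and that the source lies in $L_{q/2}$ with $q/2>3/2$. Hence the temperature stays bounded at a moving defect.
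\end{remark}

\section{Stability and long-time behavior}\label{sec:stab}

Let $m_*=Q_0n\in\cD_N$ satisfy $h(m_*)=0$. In the corresponding chart, $H$ is analytic from a neighborhood of $0$ in $Z_1$ to $Z_0$, and $H(0)=0$. By Appendix~\ref{app:B}, $H'(0)+L$ is compact, so $H'(0)$ is Fredholm. Let $\Pi_0$ and $\Pi_1$ be bounded projections onto its kernel and its range. Then $y\mapsto(\Pi_0y,\Pi_1H(y))$ is an analytic diffeomorphism near $0$. Denote by $\bar y$ the point that it sends to $(\Pi_0y,0)$. These points form a finite-dimensional analytic manifold, and
\begin{equation}\label{bar}
\|y-\bar y\|_{Z_1}\le C\|H(y)\|_2 .
\end{equation}
Simon's argument \cite{Sim83} now gives a gradient inequality in which the defects are free to move.

\begin{lemma}\label{lem:LS}
There is $\vartheta\in(0,1/2]$ such that $|\cE(y)-\cE(0)|^{1-\vartheta}\le C\|H(y)\|_2$ for all $y$ near $0$ in $Z_1$.
\end{lemma}
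\begin{proof}
By \eqref{dE}, $\|\cE'(y)\|_{Z_1'}\le C\|H(y)\|_2$. By \eqref{bar}, $\|H\|_2\le C\|H(y)\|_2$ on the segment from $y$ to $\bar y$. Hence $|\cE(y)-\cE(\bar y)|\le C\|H(y)\|_2^2$. The classical {\L}ojasiewicz inequality on the finite-dimensional manifold gives $|\cE(\bar y)-\cE(0)|^{1-\vartheta}\le C\|H(\bar y)\|_2\le C\|H(y)\|_2$.
\end{proof}

\begin{theorem}[Stability and convergence]\label{thm:stab}
\mbox{}
\begin{enumerate}
\item[\rm(a)] Let $m_*$ be a local minimizer of $E$ in $\cD_N$, for instance any minimizer from Proposition~\ref{prop:min}. Then $U_*=(0,0,m_*)$ is stable in $\cS_N$. Every solution starting sufficiently close to $U_*$ is global and converges in $\cS_N$ to an equilibrium $(0,0,m_\infty)$ with $E(m_\infty)=E(m_*)$.
\item[\rm(b)] Every solution with $\sup_{t<T_+}[U(t)]<\infty$ is global and converges in $\cS_N$ to an equilibrium.
\end{enumerate}
\end{theorem}
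\begin{proof}
(a) By \eqref{dE}, $h(m_*)=0$. We use the chart above, and Proposition~\ref{prop:abstract} with $z^0=0$. Put $\sD=\|\nabla u\|_2+\|\nabla F\|_2+\|h\|_2$. Fix any small $\varepsilon<\delta$, and let $\mathcal B=\{\|z\|_{X_1}\le\varepsilon\}$. For $z\in\mathcal B$ the points $\bar y$ lie in a compact set on which $\Gamma$ is continuous and injective into $L_2$. So \eqref{bar} has the following consequence.

\smallskip\noindent
$(*)$ \emph{If $z_k\in\mathcal B$, $\sD_k\to0$ and $m_k\to m_\infty$ in $L_2$, then $z_k$ converges in $X_1$ to the coordinates of $(0,0,m_\infty)$, and this state is an equilibrium.}
\smallskip

Let $t_*\le T_+$ be the supremum of the times up to which $z(t)$ stays in $\mathcal B$. By Proposition~\ref{prop:abstract}(a),
\begin{equation}\label{growth}
\|z(t)\|_{X_1}\le C_0\|z(s)\|_{X_1}\qquad\text{for }0\le s<t_*,\quad s\le t<s+T_0 .
\end{equation}
In particular $t_*\ge T_0$ if $z(0)$ is small. On $[0,t_*)$ we have $e(t):=\sE(U(t))-E(m_*)\ge0$. From \eqref{energy}, Lemma~\ref{lem:LS} and Poincar\'e's inequality we get $-e'\ge c\sD^2$ and $e^{1-\vartheta}\le C\sD$. Thus $-(e^\vartheta)'\ge c\sD$ as long as $e>0$, and $\sD=0$ once $e$ has vanished. By \eqref{hardy}, $\|\pa_tm\|_2\le C\sD$. Therefore
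\begin{equation}\label{length}
\int_0^{t_*}\big(\sD+\|\pa_tm\|_2\big)\,dt\le Ce(0)^\vartheta .
\end{equation}

Suppose $t_*<\infty$. By \eqref{length} there is $s\in(t_*-T_0/2,t_*)$ with
\[
\sD(s)+\|m(s)-m_*\|_2\le\Phi(\|z(0)\|_{X_1}).
\]
If $z(0)$ is small enough, $(*)$ with $m_\infty=m_*$ implies $\|z(s)\|_{X_1}\le\varepsilon/(2C_0)$. By \eqref{growth}, the solution exists and stays in $\mathcal B$ up to the time $s+T_0>t_*$. This is a contradiction. So $t_*=\infty$, and $U_*$ is stable.

By \eqref{length}, $m(t)$ has a limit $m_\infty$ in $L_2$, and there are times $s_k\to\infty$ with $0<s_{k+1}-s_k<T_0$ and $\sD(s_k)\to0$. By $(*)$, $z(s_k)$ converges to an equilibrium $z_\infty$. Proposition~\ref{prop:abstract}(a) gives $\|z(t)-z_\infty\|_{X_1}\le C_0\|z(s_k)-z_\infty\|_{X_1}$ on $[s_k,s_{k+1}]$. Hence $z(t)\to z_\infty$. Lemma~\ref{lem:LS} shows that $E(m_\infty)=E(m_*)$.

(b) The solution is global by Theorem~\ref{thm:local}(c). By \eqref{energy} there are $t_k\to\infty$ with $\sD(t_k)\to0$. As in Lemma~\ref{lem:chart}(a), a subsequence of $m(t_k)$ has a weak limit $m_*=Q_0n\in\cD_N$. The explicit formulas following \eqref{chart2} represent $m(t_k)$ by $(p_k,\varpi_k,w_k)$, with $p_k,\varpi_k\to0$ and $w_k\rightharpoonup0$ in $H^2$. In particular, $w_k\to0$ in $L_\infty\cap W^1_3$.

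Let $H_k$ and $H_*$ be the expressions \eqref{H} for $m(t_k)$ and $m_*$. The expansion \eqref{split}--\eqref{principal}, with $(V_{\varpi_k},n\times w_k)$ in place of $(\omega,\xi)$, gives
\[
H_k=H_*-Lw_k+o(1)\quad\text{in }L_2 .
\]
Since $H_k\to0$ and $Lw_k\rightharpoonup0$, we get $H_*=0$ and then $Lw_k\to0$. By Proposition~\ref{prop:L}(a), $w_k\to0$ in $H^2$. So $U(t_k)\to(0,0,m_*)$ in $\cS_N$. As $\sE$ decreases, $e(t)\ge0$ for all $t$. The proof of (a) used minimality only to obtain $h(m_*)=0$ and $e\ge0$. It therefore applies to $U(t_k+\cdot)$ for large $k$.
\end{proof}

\begin{remark}
(a) In the unit ball with $g(x)=x$, the map $\hx$ is the unique minimizer \cite{BCL86}. A hedgehog that is released slightly off center, in a fluid at rest, therefore returns to the center. By Theorem~\ref{thm:motion} it does so by setting the fluid in motion.

(b) If $u$ and $F$ are deleted from all spaces and equations, the proofs of Theorems~\ref{thm:local} and~\ref{thm:stab} are unchanged. Both theorems thus hold for the LLG equation $\pa_tm=\alpha h-\beta m\times h$ with Bloch points, and in particular for the harmonic map heat flow into $\bS^2$.
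\end{remark}

\appendix

\section{Elliptic systems in weighted spaces}\label{app:A}

For $\delta\in\bR$, let $\cK^k_\delta$ be the space of functions on $\bR^3\setminus\{0\}$ with
\[
\sum_{i\le k}\int r^{2(i-\delta)-3}|\nabla^iw|^2\,dx<\infty,\qquad r=|x|.
\]
Sobolev's inequality on dyadic shells gives $|w|\le Cr^\delta$ for $w\in\cK^2_\delta$. Near the origin, $\cK^0_{-3/2}$, $\cK^1_{-1/2}$ and $\cK^2_{1/2}$ coincide with $L_2$, $H^1$ and $H^2_\circ$.

We use two homogeneous elliptic systems. The first is the Stokes-type operator in \eqref{brink}, acting from $\cK^2_\delta\times\cK^1_{\delta-1}$ to $\cK^0_{\delta-2}\times\cK^1_{\delta-1}$. The second acts on fields orthogonal to $\hx$, from $\cK^2_\delta$ to $\cK^0_{\delta-2}$:
\begin{equation}\label{L0}
L_0=-P_{\hx}\Delta-\frac2{r^2}=-\pa_r^2-\frac2r\pa_r+\frac1{r^2}\cJ,\qquad\cJ=-P_{\hx}\Delta_{\bS^2}-2 .
\end{equation}
A number $\gamma\in\mathbb C$ is an \emph{exponent} if the system has a nontrivial null solution that is homogeneous of degree $\gamma$, the pressure being of degree $\gamma-1$. The following theorem is due to Kondrat'ev \cite{Kon67}; see \cite{LM85} for Douglis--Nirenberg systems.

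\begin{theorem}\label{thm:K}
If no exponent has real part $\delta$, the operator is an isomorphism between the above spaces. Let $\delta<\delta'$ be two such weights, and let the data belong to both target spaces. Then the two solutions differ by a finite sum of null solutions of the form $r^\gamma\sum_k(\log r)^kw_k(\hx)$, where the $\gamma$ are exponents with $\delta<\operatorname{Re}\gamma<\delta'$.
\end{theorem}

The eigenfields of $\cJ$ are $\nabla_{\bS^2}\psi$ and $\hx\times\nabla_{\bS^2}\psi$, where $\psi$ is a spherical harmonic of degree $l\ge1$. The eigenvalue is $l(l+1)-2$. Thus $\cJ\ge0$ and
\[
\ker\cJ=\{e\times\hx+P_{\hx}f:\ e,f\in\bR^3\}.
\]
The exponents of $L_0$ are the roots of $\gamma(\gamma+1)=l(l+1)-2$. These roots are simple, so no logarithms occur. For $l=1$ they are $0$ and $-1$. The only exponent in $(-1,3/2)$ is $0$.

\section{Properties of the nonlinear maps}\label{app:B}

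\begin{proof}[Proof of Proposition~\ref{prop:structure}]
Write $\zeta=(\omega(v),\xi(v))$. Let $c$ stand for coefficients that are bounded in $x$ and holomorphic in $(p,\zeta)$, and that may contain $n$ and $Q_0$ without derivatives.

\emph{The effective field.} Expanding \eqref{H} produces terms of the types
\[
c\nabla^2\zeta,\quad c\nabla n\nabla\zeta,\quad c\nabla\zeta\nabla\zeta,\quad c\nabla Q_0\nabla\zeta,\quad c\nabla\zeta,
\]
and terms of the types $c\nabla^2Q_0$, $c\nabla n\nabla Q_0$, $c\nabla Q_0$ and $P_n\Delta_pn$. The last one is smooth and vanishes near the defects. In the first group we regard the last factor as the linear variable. By \eqref{hardy} and $L_3\cdot L_6\subset L_2$, we obtain
\begin{equation}\label{split}
H(y)=-\mathsf L(y)y+H_0(y),
\end{equation}
where $\mathsf L(y)\in\cL(Z_1,Z_0)$ and $H_0(y)\in Z_0$ are holomorphic and bounded for small $|y|_Y$.

Let $\dot y=\dot v+\tau_{\dot p}$ and $\eta=\omega(\dot v)+\xi(\dot v)$, so that $\eta\times n=\dot v$. Up to a term $c\nabla Q_0\nabla\eta$, the field $-\mathsf L(0)\dot y$ equals
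\begin{equation}\label{principal}
P_n(\Delta\eta\times n+2\pa_i\eta\times\pa_in)=-L\dot y+L\tau_{\dot p}-P_n(\eta\times h(n)).
\end{equation}
Since $\nabla Q_0\in L_6$, it follows that $\mathsf L(0)-L$ is compact. The operator $H_0'(0)$ is bounded with respect to $|\cdot|_Y$, so $H'(0)+L$ is compact as well.

\emph{The equation for $y$.} Functions in $L_\infty\cap W^1_3$ are multipliers on $L_2$ and on $H^1$. So if $\delta_1$ is small and $|y|_Y<\delta_1$, then $M(v)$ is invertible on $Z_0$ and on $Z_*$, with a bounded holomorphic inverse. We apply $M(v)^{-1}$ to \eqref{eq:y}. The terms outside the bracket go into $\sA$ and $\sF$. Here $\hat u_iN_i=\sC\hat u+\hat u_iQ^{\sT}(\pa_iQ)n$, and the last term is bounded in $L_2$ by $C\|\nabla Q\|_3\|\hat u\|_6$.

Because $\omega(\tau_{p'})=0$, the bracket in \eqref{eq:y} equals
\[
\big((G(\xi(v))-I)(n\times\tau_{p'})\big)\times n+(\mathsf b-V_{p'})\cdot\nabla n+\mathsf b_iQ^{\sT}(\pa_iQ)n .
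\]
By \eqref{lift}, $G(\xi(v))-I\in H^2_\circ$. So the first term lies in $H^1$ by \eqref{hardy}. This is the reason for splitting $v$ into $\omega$ and $\xi$. The second term is smooth, since $D=I$ near the defects, and the third lies in $H^1$. All three are orthogonal to $n$ and compactly supported in $\Omega$. After applying $M(v)^{-1}$ they form the third component of $\sB(z)p'$, which thus belongs to $Z_*$.

\emph{The equations for $\hat u$ and $\hat F$.} In \eqref{eq:u} let $\varphi$ be the Piola transform of a fixed $\hat\varphi\in H^1_{0,\sigma}$. Then
\[
(\varphi\cdot\nabla m|h)=(\sC\hat\varphi|H)+(\hat\varphi_iQ^{\sT}(\pa_iQ)n\,|\,H),
\]
and the last term is bounded by $C\|\hat\varphi\|_6\|\nabla Q\|_3\|H\|_2$. We split $H$ according to \eqref{split}. The diffusion terms have smooth coefficients that are holomorphic in $p$. The products $\hat u\otimes\hat u$ and $\hat F\hat F^{\sT}$ are estimated by $L_3\cdot L_6\subset L_2$. The products $\hat u\nabla\hat F$ and $\hat F\nabla\hat u$ are estimated by $L_3\cdot L_2\subset L_{6/5}\subset H^{-1}$. In each case the $L_3$-factor is treated as a coefficient of $\sA(z)$. This proves (a).

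At a point $(\hat u,\hat F,0)\in X_1$ these coefficients, as well as $\nabla Q_0$, lie in $L_6$. The corresponding operators are compact by Rellich's theorem. Together with \eqref{principal} this gives (d).

Finally,
\[
(\pa_tu|\varphi)=(J^{-1}D^{\sT}D\,\pa_t\hat u\,|\,\hat\varphi)+(k|\hat\varphi),\qquad(\pa_tF)\circ\Psi_p=\pa_t\hat F-\mathsf b\cdot\nabla\hat F,
\]
where $k\in L_2$ is bilinear in $p'$ and $(\hat u,\nabla\hat u)$, with coefficients holomorphic in $p$. The terms $-P_Hk$ and $\mathsf b\cdot\nabla\hat F$ are the first two components of $\sB(z)p'$. This proves (b).

The remaining term is $\sK(p)z'=\big(P_H(I-J^{-1}D^{\sT}D)\pa_t\hat u,\,0,\,0\big)$. By \cite{FM70}, $[L_{2,\sigma},H^1_{0,\sigma}]_{1/4}=H^{1/4}\cap L_{2,\sigma}$. For a smooth symmetric matrix field $\mathsf G$, the operator $P_H\mathsf G$ is bounded on this space, with norm at most $C\|\mathsf G\|_{C^1}$. By symmetry it is bounded on the dual space. By reiteration it is bounded on $(H^{-1}_\sigma,H^1_{0,\sigma})_{1/2,\infty}$. This proves (c).
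\end{proof}

\end{document}
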